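# The topological complexity of arrangement complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farber and Grant computed the topological complexity of the space of $n$ distinct points in $\mathbb R^m$, which is the complement of the braid arrangement tensored with $\mathbb R^m$. We extend their theorem to every arrangement and to all higher topological complexities. The answer is an explicit minimum over partitions of the arrangement. For $m=2$ this proves Yuzvinsky's conjecture that the topological complexity of a complex hyperplane complement equals its zero-divisor cup length. For configurations in which only the pairs joined in a graph must be distinct, and $m$ even, the topological complexity is the rank of the graph in the planar rigidity matroid.

## 1. Introduction

For $s\ge2$, let $\mathrm{TC}_s(X)$ be the least $d$ such that $X^s$ is covered by $d+1$ open sets, over each of which the map
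$$X^{[1,s]}\to X^s,\qquad \gamma\mapsto(\gamma(1),\dots,\gamma(s))$$
has a continuous section [Fa, BGRT]. This is the reduced convention, so $\mathrm{TC}=\mathrm{TC}_2$ is one less than the invariant in [FG].

Let $\mathrm{zcl}_s(X)$ be the greatest length of a nonzero product of classes in $H^*(X^s;\mathbb Q)$ that vanish on the diagonal. Then $\mathrm{zcl}_s\le \mathrm{TC}_s$.

### Previous results

Completing work of Farber and Yuzvinsky [FY], Farber and Grant [FG] proved that for $m,n\ge2$
$$\mathrm{TC}(\mathrm{Conf}_n(\mathbb R^m))=\begin{cases}2n-3,&m\text{ even},\\ 2n-2,&m\text{ odd}.\end{cases}$$
González and Grant [GG] extended this to all $s$ and allowed point obstacles.

Other arrangements have been treated in special families. The main ones are the following.

- **Generic and general position arrangements** were treated by Yuzvinsky [Y1], Cohen and Pruidze [CP], and González, Gutiérrez and Yuzvinsky [GGY]. Their complements are homotopy equivalent to subcomplexes of products of spheres.
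- **Large arrangements.** A central complex arrangement of rank $r$ satisfies $\mathrm{TC}_s\le sr-1$. Yuzvinsky [Y2] proved equality for the class he calls large, which includes the irreducible reflection arrangements. Fieldsteel [Fi] gave a sufficient condition for equality for graphic arrangements.

Yuzvinsky conjectured that the cohomological lower bound is attained for every complex hyperplane arrangement: see [Y1] for $s=2$ and [Y2] for all $s$. To my knowledge the conjecture has remained open, as has the weaker question of whether $\mathrm{TC}$ is determined by the intersection lattice.

### Results

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$. Let $V$ and $W$ be finite-dimensional $\mathbb K$-vector spaces, with $m=\dim_{\mathbb R}W\ge2$. For each $i$ in a finite nonempty set $E$, choose $0\neq\alpha_i\in V^*$ and $b_i\in W$. Define
$$a_i:V\otimes_{\mathbb K} W\to W,\qquad a_i(x)=(\alpha_i\otimes 1)(x)-b_i,$$
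$$H_i=a_i^{-1}(0),\qquad M=(V\otimes_{\mathbb K} W)\setminus\bigcup_{i\in E}H_i .$$

For nonempty $F\subseteq E$, let $r(F)$ be the dimension of the span of $\{\alpha_i:i\in F\}$. Put $\varepsilon(F)=1$ if $\bigcap_{i\in F}H_i\ne\emptyset$, and $\varepsilon(F)=0$ otherwise. Set
$$d_s=\min_{E=F_1\sqcup\dots\sqcup F_p}\ \sum_{j=1}^p\bigl(s\,r(F_j)-\varepsilon(F_j)\bigr),$$
where the minimum is over all partitions of $E$ into nonempty blocks.

**Theorem A.** *For every such arrangement and every $s\geq 2$,*
$$\mathrm{TC}_s(M)=\mathrm{zcl}_s(M)=\begin{cases}d_s,&m\text{ even},\\ s\,r(E),&m\text{ odd}.\end{cases}$$

Take $\mathbb K=W=\mathbb C$. Since the intersection poset determines the cohomology ring, we obtain the following.

**Corollary B.** *Yuzvinsky's conjecture holds for every complex hyperplane arrangement, central or affine, and every $s\geq2$. In particular, $\mathrm{TC}_s$ of the complement depends only on the intersection poset.*

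For a simple graph $G$ on $\{1,\dots,n\}$ with at least one edge, let
$$\mathrm{Conf}_G(\mathbb R^m)=\{x\in(\mathbb R^m)^n: x_u\ne x_v\text{ for every edge }uv\}.$$

**Corollary C.** *Let $m\geq2$ be even. Then*
$$\mathrm{TC}_s(\mathrm{Conf}_G(\mathbb R^m))=\min\sum_j\bigl(s\,n_j-s-1\bigr),$$
*where the minimum is over partitions of the edge set and $n_j$ is the number of vertices met by the $j$th block. In particular, $\mathrm{TC}(\mathrm{Conf}_G(\mathbb R^m))$ is the rank of $G$ in the generic planar rigidity matroid. It equals $2n-3$ if and only if $G$ is generically rigid in the plane.*

The Farber–Grant theorem is the case of Theorem A in which $s=2$ and the arrangement comes from a complete graph.

The main new point is the upper bound for even $m$ (§§2–3). The matching lower bound (§4) combines a residue argument with a rank formula of a type familiar in rigidity theory. The odd case (§5) follows the standard method of [FY] and is included for completeness.

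For the upper bound, we join $s$ given points of $M$ by a complex polynomial curve and move inside that curve. We must then avoid a finite set of parameter values. These finite sets lie in an algebraic family of complex dimension at most $d_s$. Artin's vanishing theorem for affine varieties turns this dimension count into a bound on $\mathrm{TC}_s$.

## 2. Paths avoiding an algebraic family of finite sets

Fix $s\ge2$ and call $1,\dots,s\in\mathbb C$ the *marked points*. For a space $X$ with $s$ marked points, let $P(X)$ be the space of paths $[1,s]\to X$ that send each $t\in\{1,\dots,s\}$ to the $t$th marked point.

A *divisor* means an effective divisor on $\mathbb P^1=\mathbb C\cup\{\infty\}$. The divisors of degree $N$ form the projective space $\mathbb P^N$ of binary forms of degree $N$. We write $|D|$ for the support of $D$, and $D(K)$ for its total multiplicity on a set $K$.

A family of divisors $(D_y)_{y\in Y}$ is *upper semicontinuous* if $y\mapsto D_y(K)$ is upper semicontinuous for every closed $K\subseteq\mathbb P^1$. The degree need not be constant.

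**Theorem 2.1.** *Let $d\ge2$, and let $Z\subseteq\mathbb P^n$ be a closed algebraic set of divisors of degree $n$ with $\dim_{\mathbb C}Z\le d$. Let $(D_y)$ be an upper semicontinuous family of divisors parametrized by a manifold $Y$. Suppose that each $D_y$ avoids the marked points and satisfies $D_y\le D$ for some $D\in Z$.*

*Then $Y$ has an open cover $O_0,\dots,O_d$ with continuous maps $\gamma_a:O_a\to P(\mathbb C)$ such that the path $\gamma_a(y)$ avoids $|D_y|$ for every $y\in O_a$.*

### 2.1. Results used

We use Artin's vanishing theorem in its topological form, which needs no finiteness assumption on stalks. See [No, §1] or [Sc, Chapter 6].

**(AV)** Let $R$ be a complex affine algebraic set with its classical topology. Let $\mathcal T$ be a sheaf of abelian groups on $R$ that is locally constant on each part of a finite partition into Zariski locally closed sets. Then $H^j(R;\mathcal T)=0$ for $j>\dim_{\mathbb C} R$.

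We also use obstruction theory for sheaves of spaces, that is, objects of the $\infty$-topos $\mathrm{Shv}(X)$ of a topological space $X$.

**(S1)** Sheafification and inverse image preserve finite homotopy limits, Postnikov truncations and homotopy sheaves [Lu, §§5.5.6, 6.2.2, 6.5.1].

**(S2)** Let $q\ge2$. A $(q-1)$-connected, $q$-truncated sheaf of spaces with $q$th homotopy sheaf $\mathcal A$ (a $q$-gerbe banded by $\mathcal A$) is classified by a class in the sheaf cohomology group $H^{q+1}(X;\mathcal A)$. It has a global section if this class vanishes [Lu, §7.2.2]. No separation assumption on $X$ is needed.

**(S3)** If $X$ is paracompact Hausdorff of covering dimension at most $q$, then every $(q-1)$-connected sheaf of spaces on $X$ has a global section [Lu, Theorem 7.2.3.6].

### 2.2. A space of subdivisors

For $0\le N\le n$, let $R_N$ be the set of divisors of degree $N$ that avoid the marked points and are $\le$ some member of $Z$.

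The addition map $\mathbb P^N\times\mathbb P^{n-N}\to\mathbb P^n$ is finite. Hence the degree $N$ subdivisors of members of $Z$ form a closed algebraic subset of $\mathbb P^N$ of dimension at most $d$. For $N\geq1$, avoiding the marked points removes $s$ hyperplanes. Therefore

$$R_N\text{ is affine and }\dim_{\mathbb C}R_N\le d. \tag{1}$$

Give the set $\mathcal R=\bigsqcup_N R_N$ the topology generated by the sets $\{D:D(K)\le j\}$, where $K\subseteq \mathbb P^1$ is closed and $j$ is an integer. This topology is in general not Hausdorff: an open set containing $D$ contains every subdivisor of $D$. By the hypotheses of Theorem 2.1,
$$f:Y\to\mathcal R,\qquad f(y)=D_y,$$
is continuous.

Let $D=\sum n_pp\in\mathcal R$. For small $\delta>0$, let $B_p$ be the open spherical disc of radius $\delta$ about $p\in|D|$. The sets
$$U_\delta(D)=\Bigl\{D'\in\mathcal R:\ |D'|\subseteq\bigcup_pB_p,\quad D'(B_p)\le n_p\text{ for all }p\Bigr\}$$
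form a basis of open neighbourhoods of $D$.

Let $\iota_N:R_N\to\mathcal R$ be the inclusion, where $R_N$ has its classical topology. This map is continuous.

**Lemma 2.2.** *For every sheaf $\mathcal G$ of abelian groups on $R_N$,*
$$(\iota_{N*}\mathcal G)_D=\bigoplus_{D_0\le D,\ \deg D_0=N}\mathcal G_{D_0},
\qquad H^*(\mathcal R;\iota_{N*}\mathcal G)=H^*(R_N;\mathcal G).$$

*Proof.* The set $U_\delta(D)\cap R_N$ is the disjoint union, over the degree $N$ subdivisors $D_0\le D$, of the open sets
$$\{D'\in R_N:D'(B_p)=D_0(B_p)\text{ for all }p\}.$$
As $\delta\to0$, these form a neighbourhood basis of $D_0$ in $R_N$. This proves the stalk formula.

The formula shows that $\iota_{N*}$ is exact. Since $\iota_{N*}$ also preserves injectives, the second assertion follows. ∎

### 2.3. Joins of path spaces

Following Schwarz's approach to sectional category [Sw], we use joins. For a marked space $X$, let $J(X)$ be the simplicial join of $d+1$ copies of the singular complex $\operatorname{Sing}P(X)$.

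If $P(X)\neq\emptyset$, then $J(X)$ is $(d-1)$-connected. In particular it is simply connected, so the groups $\pi_qJ(X)$ are defined without a base point. The functor $\pi_qJ$ is invariant under homotopies fixing the marked points. It takes marked maps that are homotopy equivalences to isomorphisms.

Fix $q\ge2$. For a finite set $S\subset\mathbb C\setminus\{1,\dots,s\}$, put
$$\Pi(S)=\pi_qJ(\mathbb C\setminus S).$$
For $A\subseteq S$, inclusion of the complements induces a map $\Pi(S)\to\Pi(A)$. The next lemma is a cross-effect decomposition in the sense of Eilenberg and Mac Lane.

**Lemma 2.3.** *There is a decomposition $\Pi(S)=\bigoplus_{B\subseteq S}\Pi_B$ such that, for every $A\subseteq S$, the map $\Pi(S)\to\Pi(A)$ is onto with kernel $\bigoplus_{B\not\subseteq A}\Pi_B$.*

*Proof.* Let $\Gamma_A$ be the interval $[1,s]$ with one circle attached at $1$ for each $p\in A$. Define $g:\Gamma_S\to\mathbb C\setminus S$ by a path in $P(\mathbb C\setminus S)$ on the interval, and by a standard system of meridians on the circles.

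For every $A\subseteq S$, the restriction $g_A:\Gamma_A\to\mathbb C\setminus A$ is a homotopy equivalence. The meridians of the points of $S\setminus A$ are null-homotopic in $\mathbb C\setminus A$. So the composite
$$\Gamma_S\xrightarrow{g}\mathbb C\setminus S\hookrightarrow\mathbb C\setminus A$$
is homotopic, relative to the interval, to $g_Ac_A$, where $c_A:\Gamma_S\to\Gamma_A$ collapses the other circles. Thus $\Pi(S)\to\Pi(A)$ is identified with the map induced by the retraction $c_A$.

Let $\theta_p$ be the endomorphism of $\pi_qJ(\Gamma_S)$ induced by collapsing the circle indexed by $p$. The $\theta_p$ are commuting idempotents. The map induced by $c_A$ is onto and has the same kernel as $\prod_{p\notin A}\theta_p$. Now take $\Pi_B$ to be the image of
$$\prod_{p\in B}(1-\theta_p)\prod_{p\notin B}\theta_p .\qquad∎$$

The decomposition depends on choices. We use it only to check a surjectivity statement at one stalk at a time.

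### 2.4. A vanishing theorem on $\mathcal R$

For open $U\subseteq\mathcal R$, put
$$\mathbb C_U=\mathbb C\setminus\bigcup_{D\in U}|D|.$$
Let $\mathcal J$ be the sheaf of spaces associated with the presheaf $U\mapsto J(\mathbb C_U)$.

Write $S_D=|D|\cap\mathbb C$. Every compact subset of $\mathbb C\setminus S_D$ lies in $\mathbb C_U$ for all sufficiently small neighbourhoods $U$ of $D$. Consequently
$$\operatorname*{colim}_{U\ni D}J(\mathbb C_U)=J(\mathbb C\setminus S_D).$$
In particular, the open sets with $P(\mathbb C_U)\ne\emptyset$ cover $\mathcal R$, and this condition passes to open subsets. So $\mathcal J$ is $(d-1)$-connected.

On these open sets $J(\mathbb C_U)$ is simply connected. Hence the $q$th homotopy sheaf of $\mathcal J$ is a sheaf of abelian groups on $\mathcal R$ itself, namely the sheaf $\mathcal F$ associated with $U\mapsto\pi_qJ(\mathbb C_U)$. Its stalks are
$$\mathcal F_D=\Pi(S_D).$$
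For $D_0\le D$, the natural map $\mathcal F_D\to\mathcal F_{D_0}$ is the map $\Pi(S_D)\to\Pi(S_{D_0})$ considered above.

**Proposition 2.4.** *For every $q\geq2$, we have $H^j(\mathcal R;\mathcal F)=0$ for all $j>d$.*

*Proof.* Define
$$\mathcal F_N=\ker\Bigl(\mathcal F\to\bigoplus_{h<N}\iota_{h*}\iota_h^*\mathcal F\Bigr),\qquad \mathcal T_N=\iota_N^*\mathcal F_N.$$
Then $\mathcal F=\mathcal F_0\supseteq\dots\supseteq\mathcal F_{n+1}=0$.

As $D_0$ runs over the subdivisors of $D$ of degree less than $N$, the set $S_{D_0}$ runs over all subsets of $S_D$ with fewer than $N$ elements. Lemma 2.2 therefore gives
$$(\mathcal F_N)_D=\bigcap_{A\subseteq S_D,\ \#A<N}\ker\bigl(\Pi(S_D)\to\Pi(A)\bigr). \tag{2}$$

*Step 1: the sequence*
$$0\to\mathcal F_{N+1}\to\mathcal F_N\to\iota_{N*}\mathcal T_N\to0 \tag{3}$$
*is exact.* Only surjectivity needs proof. Fix $D$ and decompose $\Pi(S_D)$ as in Lemma 2.3. By (2),
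$$(\mathcal F_N)_D=\bigoplus_{\#B\ge N}\Pi_B .$$

Let $D_0\le D$ have degree $N$, and put $A=S_{D_0}$. Identify $\Pi(A)$ with $\bigoplus_{B\subseteq A}\Pi_B$. By (2) again, $(\mathcal T_N)_{D_0}$ is $\Pi_A$ if $\#A=N$, and is zero otherwise.

Each $N$-element subset of $S_D$ arises from exactly one such $D_0$. So by Lemma 2.2 the last map of (3), on the stalk at $D$, is the projection
$$\bigoplus_{\#B\ge N}\Pi_B\to\bigoplus_{\#B=N}\Pi_B,$$
which is onto.

*Step 2: $\mathcal T_N$ satisfies the hypothesis of* (AV). Let $R_N^\circ\subseteq R_N$ be the Zariski open set of divisors consisting of $N$ distinct points of $\mathbb C$. By (2), the stalks of $\mathcal T_N$ vanish outside $R_N^\circ$.

Let $D\in R_N^\circ$. Take $U=U_\delta(D)$ with $\delta$ small, and put $X=\mathbb C\setminus\bigcup_p\overline B_p$. The inclusion $X\subseteq\mathbb C_U$ gives a map from the constant sheaf $\pi_qJ(X)$ to $\mathcal F|_U$.

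Each $D'\in U\cap R_N$ has exactly one point in each disc. So $X\to\mathbb C\setminus S_{D'}$ is a homotopy equivalence, and it remains one after any collection of discs and the corresponding points are filled in. By (2), our map identifies $\mathcal T_N|_{U\cap R_N}$ with the constant sheaf on a fixed subgroup of $\pi_qJ(X)$. Thus $\mathcal T_N$ is locally constant on $R_N^\circ$.

*Step 3.* By (1), (AV) and Lemma 2.2,
$$H^j(\mathcal R;\iota_{N*}\mathcal T_N)=H^j(R_N;\mathcal T_N)=0\qquad(j>d).$$
Descending induction on $N$, using (3), finishes the proof. ∎

### 2.5. Proof of Theorem 2.1

The truncation $\tau_{\le d-1}\mathcal J$ is the final sheaf, so it has a global section. Suppose that $q\ge d$ and that $\tau_{\le q-1}\mathcal J$ has a global section. The fibre of
$$\tau_{\le q}\mathcal J\to\tau_{\le q-1}\mathcal J$$
over that section is a $q$-gerbe banded by the $q$th homotopy sheaf of $\mathcal J$. Since $q+1>d$, this gerbe has a section by (S2) and Proposition 2.4. By induction, every $\tau_{\le q}\mathcal J$ has a global section.

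Take $q\geq\dim Y$. By (S1), $\tau_{\le q}f^*\mathcal J$ has a global section. The fibre of $f^*\mathcal J\to\tau_{\le q}f^*\mathcal J$ over it is $q$-connected. By (S3), $f^*\mathcal J$ has a global section.

It remains to turn this section into an open cover. Let $Q\to Y$ be the fibrewise join whose points over $y$ are the formal convex combinations
$$\sum_{a=0}^dt_a\gamma_a,\qquad\gamma_a\in P(\mathbb C\setminus|D_y|).$$
Give $Q$ Milnor's topology. Thus a map into $Q$ is continuous exactly when $y$ and the $t_a$ are continuous, and each $\gamma_a$ is continuous, as a map into $P(\mathbb C)$, on the set where $t_a>0$.

For open $O\subseteq Y$, let $\mathcal S(O)$ be the Kan complex whose $j$-simplices are the maps $O\times\Delta^j\to Q$ over $Y$. Then $\mathcal S$ is a sheaf of spaces. Indeed, given an open cover of $O$, the homotopy limit of $\mathcal S$ over its Čech nerve is the space of maps over $Y$ from the realization of that nerve to $Q$. A partition of unity shows that this realization is homotopy equivalent to $O$ over $O$ [Se, §4].

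Every path in $\mathbb C_U$ avoids $|D_y|$ for all $y\in f^{-1}(U)$. Taking families constant in $y$ therefore defines maps
$$J(\mathbb C_U)\to\mathcal S(f^{-1}U),$$
natural in $U$. They induce a map $\mathcal J\to f_*\mathcal S$, and by adjunction a map $f^*\mathcal J\to\mathcal S$.

Hence $\mathcal S(Y)\ne\emptyset$, that is, $Q\to Y$ has a continuous section. The open sets $O_a=\{t_a>0\}$ and the maps $\gamma_a$ are as required. ∎

## 3. The upper bound for even $m$

Suppose $m=2k$. If $\mathbb K=\mathbb R$, choose a complex structure on $W$. Then $V\otimes_{\mathbb R}W=V_{\mathbb C}\otimes_{\mathbb C}W$, and complexifying the $\alpha_i$ changes none of $M$, $r$, $\varepsilon$. So in §§3–4 we assume $\mathbb K=\mathbb C$ and $W=\mathbb C^k$.

**Proposition 3.1.** $\mathrm{TC}_s(M)\le d_s$.

*Proof.* Every block contributes at least $s-1$ to the sum defining $d_s$. If $d_s=1$, then $s=2$ and $r(E)=\varepsilon(E)=1$. In that case $M\simeq S^{2k-1}$, which has $\mathrm{TC}=1$ [Fa]. So assume $d_s\ge2$.

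Let $\mathrm{Pol}$ be the $s$-dimensional space of polynomials in one variable of degree at most $s-1$. We regard these as binary forms of degree $s-1$, so each nonzero element has a divisor of degree $s-1$ on $\mathbb P^1$.

*The family of divisors.* For $y=(y_1,\dots,y_s)\in M^s$, let $p_y:\mathbb C\to V\otimes W$ be the polynomial map of degree at most $s-1$ with $p_y(t)=y_t$ for $t=1,\dots,s$. It depends continuously on $y$.

The $k$ components of $a_i\circ p_y$ lie in $\mathrm{Pol}$ and have no common zero at a marked point. Let $D_{i,y}$ be the divisor of their greatest common divisor as binary forms, and put
$$D_y=\sum_{i\in E}D_{i,y}.$$
Then $D_y$ avoids the marked points, and
$$p_y(\mathbb C\setminus|D_y|)\subseteq M. \tag{4}$$

*Upper semicontinuity.* Let $y_\nu\to y$. Every subsequence has a further subsequence along which $D_{i,y_\nu}$ has constant degree and converges to a divisor $D'$. Divisibility of binary forms is a closed condition, so $D'\le D_{i,y}$. For closed $K$ and large $\nu$ in this subsequence,
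$$D_{i,y_\nu}(K)\le D'(K)\le D_{i,y}(K).$$
Thus each family $(D_{i,y})$ is upper semicontinuous, and so is their sum.

*The algebraic set $Z$.* Fix a partition of $E$ attaining $d_s$. For a linear functional $\ell:W\to\mathbb C$ and a block $F$, consider
$$A_{F,\ell}=\bigl\{\bigl((\alpha_i\otimes1)(p)-\ell(b_i)\bigr)_{i\in F}:\ p\in V\otimes\mathrm{Pol}\bigr\}\subseteq\mathrm{Pol}^F .$$
This is an affine subspace of dimension $s\,r(F)$. If $\varepsilon(F)=1$, it contains $0$ and is a linear subspace.

On the open subset of $A_{F,\ell}$ where no coordinate is the zero polynomial, consider the morphism
$$(g_i)_{i\in F}\mapsto\sum_{i\in F}\operatorname{div}g_i.$$
When $\varepsilon(F)=1$, it is invariant under scaling. In either case its image has dimension at most $s\,r(F)-\varepsilon(F)$. Add these divisors over all blocks and take the Zariski closure. This gives an algebraic set $Z_\ell\subseteq\mathbb P^{(s-1)\#E}$ of dimension at most $d_s$.

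Choose a set $\Lambda\subset W^*$ of $(k-1)\#E+1$ functionals, any $k$ of which are linearly independent. Put $Z=\bigcup_{\ell\in\Lambda}Z_\ell$, so that $\dim Z\le d_s$.

Given $y$, each nonzero vector $a_i(y_1)$ is killed by at most $k-1$ members of $\Lambda$. So there is $\ell\in\Lambda$ such that none of the polynomials $\ell\circ a_i\circ p_y$ is zero. Then
$$D_y\le\sum_{i\in E}\operatorname{div}(\ell\circ a_i\circ p_y)\in Z_\ell .$$

Theorem 2.1 now applies with $Y=M^s$ and $d=d_s$. By (4), the maps $y\mapsto p_y\circ\gamma_a(y)$ are sections of $M^{[1,s]}\to M^s$ over $d_s+1$ open sets that cover $M^s$. ∎

## 4. The lower bound for even $m$

For $\ell\in W^*$, put $\bar a_i=\alpha_i-\ell(b_i)$. This is an affine function on $V$, with zero set a hyperplane $\bar H_i$. Let $\bar M\subset V$ be the complement of these hyperplanes. Call $\ell$ *admissible* if for every $F\subseteq E$
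$$\bigcap_{i\in F}\bar H_i\neq\emptyset\iff\bigcap_{i\in F}H_i\ne\emptyset .$$

Admissible functionals exist. Indeed, $\bigcap_{i\in F}H_i$ is empty exactly when there is a relation $\sum_{i\in F}c_i\alpha_i=0$ with $\sum_{i\in F}c_ib_i\ne0$. Choose one such relation for each $F$ with empty intersection, and take $\ell$ nonzero on the resulting finitely many vectors. Fix an admissible $\ell$.

Let $e_i\in H^{m-1}(M;\mathbb Q)$ be the pullback under $a_i$ of a fixed generator of $H^{m-1}(W\setminus0;\mathbb Q)$.

### 4.1. Logarithmic forms detect cohomology classes

We first recall deletion and restriction, which apply for either parity of $m$. Suppose the $H_i$ are distinct, and fix $j\in E$. Let $M'$ be the complement of the $H_i$ with $i\ne j$, and let $M''=H_j\cap M'$.

After a translation we may assume $b_j=0$. Then $H_j=(\ker\alpha_j)\otimes W$, and $M''$ is the complement of an arrangement of the same kind, possibly empty, of rank $r(E)-1$. Here we discard those $a_i$ that restrict to nonzero constants; their classes $e_i$ restrict to zero.

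The map $a_j$ trivializes the normal bundle of $M''$ in $M'$. So there is a Gysin exact sequence
$$H^h(M')\to H^h(M)\xrightarrow{\ \partial\ }H^{h-m+1}(M''),\qquad \partial(e_j\,u|_M)=\pm u|_{M''} \tag{5}$$
for $u\in H^*(M')$.

For $k=1$, the next lemma is part of Brieskorn's description of the cohomology of $M$.

**Lemma 4.1.** *Let $\Phi$ be a homogeneous element of the rational exterior algebra on symbols $\xi_i$, $i\in E$. If the differential form $\Phi(d\log\bar a_i)$ on $\bar M$ is nonzero, then $\Phi(e_i)\ne0$ in $H^*(M;\mathbb Q)$.*

*Proof.* We induct on the degree of $\Phi$, for all arrangements simultaneously. Degree zero is clear.

By admissibility, $\bar H_i=\bar H_j$ if and only if $H_i=H_j$. In that case $a_i$ is a complex multiple of $a_j$, so $e_i=e_j$ and $d\log\bar a_i=d\log\bar a_j$. We may therefore assume that the $H_i$ are distinct.

For each $j$, write $\Phi=\xi_j\Psi_j+\Psi_j'$, where $\Psi_j$ and $\Psi_j'$ do not involve $\xi_j$. Suppose that for every $j$ the form $\Psi_j(d\log\bar a_i)$ pulls back to zero on $\bar H_j$. Then $\Phi(d\log\bar a_i)$ has no pole along any $\bar H_j$, so its coefficients are polynomials. These coefficients are linear combinations of nonempty products of the functions $1/\bar a_i$, so they tend to zero at infinity along a generic line. Hence they vanish, contrary to hypothesis.

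So for some $j$ the pullback of $\Psi_j(d\log \bar a_i)$ to $\bar H_j$ is nonzero. The functional $\ell$ is admissible for the restricted arrangement. By induction, $\Psi_j(e_i)|_{M''}\ne0$. By (5),
$$\partial\,\Phi(e_i)=\pm\Psi_j(e_i)|_{M''}\ne0.\qquad∎$$

### 4.2. A rank formula

On $\bar M^s$, consider the $1$-forms
$$\eta_{i,t}=d\log\bar a_i(x_t)-d\log\bar a_i(x_1),\qquad i\in E,\quad 2\le t\le s.$$
Let $\rho(F)$ be the rank, at a generic point, of the forms $\eta_{i,t}$ with $i\in F$.

Formulas of the following type are known in the theory of rigidity and parallel redrawings [LY, Wh, DMR]. We give a proof that includes affine arrangements.

**Lemma 4.2.** *There is a partition $E=F_1\sqcup\dots\sqcup F_p$ such that*
$$\rho(E)=\sum_j\bigl(s\,r(F_j)-\varepsilon(F_j)\bigr).$$
*In particular, $\rho(E)\ge d_s$.*

*Proof.* We induct on $\#E$. Apply $\alpha_i$ and $\bar a_i$ coordinatewise, to get maps $V^s\to\mathbb C^s$. Choose $x\in\bar M^s$ at which all the ranks $\rho(F)$ are attained. The common kernel of the $\eta_{i,t}$ at $x$ is
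$$N_x=\{v\in V^s:\ \alpha_i(v)=c_i\,\bar a_i(x)\text{ for some scalars }c_i,\ i\in E\}.$$
The scalars $c_i=c_i(v)$ are determined by $v$.

*Case 1: for each $v\in N_x$, all the $c_i(v)$ are equal.* Their common value is a linear functional $c$ on $N_x$. Its kernel is $(\bigcap_i\ker\alpha_i)^s$, which has codimension $s\,r(E)$ in $V^s$.

A vector $v$ lies in $N_x$ and has $c(v)=1$ exactly when $\bar a_i(x-v)=0$ for all $i$. Such a $v$ exists if and only if $\varepsilon(E)=1$. Hence $\rho(E)=s\,r(E)-\varepsilon(E)$, and the partition with one block works.

*Case 2: for some $v\in N_x$, the $c_i=c_i(v)$ are not all equal.* Define a *stress* to be a tuple of covectors $\omega_i\in(\mathbb C^s)^*$, $i\in E$, such that
$$\omega_i(\bar a_i(x))=0\ \text{ for all }i,\qquad\sum_i\omega_i\circ\alpha_i=0.$$
For fixed $i$, the values at $x$ of the forms $\eta_{i,t}$ are a basis of $\{\omega\circ\alpha_i:\omega(\bar a_i(x))=0\}$. So the stresses supported on a subset $F$ form a space of dimension $(s-1)\#F-\rho(F)$.

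The rank is constant near $x$. Hence $v$ extends to a local holomorphic section of the kernel bundle, and the $c_i$ extend to holomorphic functions. Differentiating $\alpha_i(v)=c_i\bar a_i$ at $x$ in a direction $u\in V^s$ gives
$$\alpha_i(\partial_uv)=(\partial_uc_i)\,\bar a_i(x)+c_i\,\alpha_i(u).$$
Apply a stress $(\omega_i)$ and sum over $i$. This gives $\sum_ic_i\,\omega_i(\alpha_i(u))=0$ for all $u$. So $(c_i\omega_i)$ is again a stress.

The space of stresses is therefore invariant under the diagonal operator $(c_i)$. Hence it is the direct sum of the spaces of stresses supported on the level sets $E_1,\dots,E_h$ of $i\mapsto c_i$. Comparing dimensions gives $\rho(E)=\sum_j\rho(E_j)$. Each $E_j$ is a proper subset of $E$, so the induction hypothesis applies to it. ∎

### 4.3. Proof of Theorem A for even $m$

By Lemma 4.2, some $d_s$ of the forms $\eta_{i,t}$ have nonzero wedge product. The space $M^s$ is the complement of the product arrangement in $V^s\otimes W$, for which $\ell$ is admissible. By Lemma 4.1, the corresponding $d_s$ classes
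$$\mathrm{pr}_t^*e_i-\mathrm{pr}_1^*e_i\in H^{m-1}(M^s;\mathbb Q)$$
have nonzero product. Each of them vanishes on the diagonal. Together with Proposition 3.1, this gives
$$d_s\le\mathrm{zcl}_s(M)\le\mathrm{TC}_s(M)\le d_s.\qquad∎$$

## 5. Proof of Theorem A for odd $m$

Here $m\ge3$. Put $r=r(E)$, and remove repetitions among the $H_i$.

By general position, $M$ is $(m-2)$-connected, hence simply connected. Induction on $\#E$, using the sequence (5) with arbitrary constant coefficients, shows that the cohomology of $M$ vanishes above degree $r(m-1)$. So $M$ is homotopy equivalent to a complex of dimension at most $r(m-1)$.

A $c$-connected complex of dimension $h$ satisfies $\mathrm{TC}_s\le sh/(c+1)$ [BGRT]. Hence $\mathrm{TC}_s(M)\le sr$.

For the lower bound, number the indices so that $\alpha_1,\dots,\alpha_r$ are linearly independent. Induction on $r$, using (5), shows that $e_1\cdots e_r\ne0$. Write $e_i^{(t)}=\mathrm{pr}_t^*e_i$. These classes have even degree and square zero, so
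$$\prod_{i=1}^r\Bigl[(e_i^{(2)}-e_i^{(1)})^2\prod_{t=3}^s(e_i^{(t)}-e_i^{(1)})\Bigr]=(-2)^r\prod_{t=1}^s\mathrm{pr}_t^*(e_1\cdots e_r)\ne0.$$
The left side is a product of $sr$ classes that vanish on the diagonal. Thus $\mathrm{zcl}_s(M)\ge sr$. ∎

## 6. Graphs

*Proof of Corollary C.* Take $V=\mathbb R^n$, $W=\mathbb R^m$, $\alpha_{uv}=x_u-x_v$ and $b_{uv}=0$. Then $\varepsilon$ is identically $1$. For an edge set $F$, the rank $r(F)$ is the number of vertices met by $F$ minus the number of its connected components.

Splitting a disconnected block into its components decreases both the sum defining $d_s$ and the sum in Corollary C. On partitions into connected blocks the two sums agree. This proves the formula.

For $s=2$, the formula reads $\min\sum_j(2n_j-3)$. By the theorem of Lovász and Yemini [LY], this is the rank of $G$ in the generic planar rigidity matroid. Generic rigidity in the plane means that this rank is $2n-3$. ∎

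**Complete graphs.** Among the partitions attaining the minimum in Corollary C, choose one with the fewest blocks. Merging two blocks that share at least two vertices does not increase the sum. Neither does merging three blocks that contain the three sides of a triangle. So every triangle lies in a single block, and for $K_n$ there is only one block. Thus
$$\mathrm{TC}_s(\mathrm{Conf}_n(\mathbb R^m))=\begin{cases}s(n-1)-1,&m\text{ even},\\ s(n-1),&m\text{ odd},\end{cases}$$
in agreement with [FG] and [GG].

**An example far from the dimension bound.** Arrange $q\ge4$ copies of $K_4$ in a cycle, with consecutive copies sharing one vertex and all shared vertices distinct. The resulting graph $G$ is 2-connected, so its arrangement is irreducible. It has $3q$ vertices and rank $r=3q-1$.

The partition into the copies of $K_4$ bounds the rigidity rank by $5q$. Conversely, delete from each copy the edge between its two unshared vertices. What remains has $5q$ edges and is built from a $q$-cycle by adding vertices of degree two, so it is independent in the rigidity matroid. Hence, for every even $m$,
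$$\mathrm{TC}(\mathrm{Conf}_G(\mathbb R^m))=5q.$$
The earlier upper bound $2r-1$ equals $6q-3$, so it exceeds the true value by an arbitrarily large amount.

## References

[BGRT] I. Basabe, J. González, Y. Rudyak, D. Tamaki, *Higher topological complexity and its symmetrization*, Algebr. Geom. Topol. 14 (2014).

[CP] D. C. Cohen, G. Pruidze, *Motion planning in tori*, Bull. London Math. Soc. 40 (2008); arXiv:math/0703069.

[DMR] M. Develin, J. L. Martin, V. Reiner, *Rigidity theory for matroids*, Comment. Math. Helv. 82 (2007); arXiv:math/0503050.

[Fa] M. Farber, *Topological complexity of motion planning*, Discrete Comput. Geom. 29 (2003).

[FG] M. Farber, M. Grant, *Topological complexity of configuration spaces*, Proc. Amer. Math. Soc. 137 (2009); arXiv:0806.4111.

[FY] M. Farber, S. Yuzvinsky, *Topological robotics: subspace arrangements and collision free motion planning*, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).

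[Fi] N. Fieldsteel, *Topological complexity of graphic arrangements*, in Topological Complexity and Related Topics, Contemp. Math. 702 (2018).

[GG] J. González, M. Grant, *Sequential motion planning of non-colliding particles in Euclidean spaces*, Proc. Amer. Math. Soc. 143 (2015).

[GGY] J. González, B. Gutiérrez, S. Yuzvinsky, *The higher topological complexity of subcomplexes of products of spheres—and related polyhedral product spaces*, arXiv:1501.07474.

[LY] L. Lovász, Y. Yemini, *On generic rigidity in the plane*, SIAM J. Algebraic Discrete Methods 3 (1982).

[Lu] J. Lurie, *Higher Topos Theory*, Ann. of Math. Studies 170, Princeton University Press, 2009.

[No] M. V. Nori, *Constructible sheaves*, in Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Institute of Fundamental Research, 2002.

[Sc] J. Schürmann, *Topology of Singular Spaces and Constructible Sheaves*, Birkhäuser, 2003.

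[Se] G. Segal, *Classifying spaces and spectral sequences*, Publ. Math. IHÉS 34 (1968).

[Sw] A. S. Schwarz, *The genus of a fiber space*, Amer. Math. Soc. Transl. 55 (1966).

[Wh] W. Whiteley, *Some matroids from discrete applied geometry*, in Matroid Theory, Contemp. Math. 197 (1996).

[Y1] S. Yuzvinsky, *Topological complexity of generic hyperplane complements*, in Topology and Robotics, Contemp. Math. 438 (2007); arXiv:math/0701445.

[Y2] S. Yuzvinsky, *Higher topological complexity of Artin type groups*, in Configuration Spaces: Geometry, Topology and Representation Theory, Springer, 2016; arXiv:1411.1778.
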